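\documentclass{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{defn*}{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\adv}{adv}
\DeclareMathOperator{\codim}{codim}
\newcommand{\NC}{\mathsf{NC}^1}
\newcommand{\TC}{\mathsf{TC}^0}
\newcommand{\Ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Er}{\mathsf{E}}
\newcommand{\enc}[2]{\xrightarrow{\;#1,\ #2\;}}

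\begin{document}

\title{Reconstruction below the Kesten--Stigum bound is $\NC$-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the conjecture of Moitra, Mossel and Sandon that, for every broadcast
model on a regular tree strictly below the Kesten--Stigum bound, guessing the
root better than chance is $\NC$-hard on average.
\end{abstract}

\section{Introduction}

In a broadcast model a label at the root of a tree is handed down the edges by
independent steps of a Markov chain, and one tries to recover it from the labels
at a distant level. This problem appears in phylogenetics, community detection
and random constraint satisfaction. It has two natural thresholds. One is the
reconstruction threshold, beyond which recovery is possible at all. The other is
the Kesten--Stigum bound
\begin{equation}
d\lambda^2=1,
\end{equation}
where $d$ is the number of children of a vertex and $\lambda$ is the second
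eigenvalue of the chain. Above this bound it is enough to count how often each
label occurs at the leaves~\cite{KS,MP}.

The two thresholds agree for the symmetric channels with two
labels~\cite{EKPS} and three labels~\cite{Sly11,OAI}. They differ for very
asymmetric binary channels~\cite{Mos01}, for Potts models with five or more
labels~\cite{Sly11} and for the hard-core model of large degree~\cite{BW}. For
proper $q$-colourings the gap is wide: reconstruction begins at
$d=(1+o(1))q\log q$~\cite{MP,Sly09,SZ}, while the Kesten--Stigum bound is
$d=(q-1)^2$.

In the gap, the known algorithms pass messages through the whole height of the
tree. Moitra, Mossel and Sandon~\cite{MMS} conjectured that this depth is
necessary, in the sense that below the Kesten--Stigum bound any nontrivial
recovery of the root is $\NC$-complete (see also~\cite{MosICM,KM}). They proved
this for a specially designed chain with sixteen labels and $\lambda=0$. We
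prove it for every chain. One part of the proof parallels the method by which Sly and
Zhang~\cite{SZ} obtained reconstruction of colourings below the freezing
threshold.

\subsection{Definitions and Main Results}

Fix $d,q\ge2$ and an irreducible aperiodic transition matrix $M$ on
$[q]=\{1,\dots,q\}$. Entries of $M$ may vanish, and $M$ need not be reversible.
Let $\pi$ be its stationary law and $\lambda$ the largest modulus of an
eigenvalue other than $1$. On the $d$-ary tree with root $\rho$, draw
$\sigma_\rho$ from $\pi$, and give the children of each vertex $v$ independent
labels with law $M(\sigma_v,\cdot)$. Write $L_n$ for the $n$-th level,
$\Omega_n=[q]^{L_n}$, and $P^n_a$ for the law of $\sigma_{L_n}$ given
$\sigma_\rho=a$. Constants depend only on $d$ and $M$ unless we say otherwise.

\begin{defn*}[Advantage]
A \emph{test} is a function $F:\Omega_n\to\{0,1\}$. Its \emph{advantage} is
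\[
\adv(F)=\max_{a,b\in[q]}\big(P_a^n(F=1)-P^n_b(F=1)\big).
\]
The model is \emph{reconstructible} if there are tests $F_n$ on $\Omega_n$ whose
advantages are bounded away from zero.
\end{defn*}

If an estimator $\hat\sigma$ equals $\sigma_\rho$ with probability
$\max_a\pi_a+\delta$, then one of the tests $\Ind{\hat\sigma=a}$ has advantage
at least $\delta$. So hardness for tests implies hardness for estimators.

All circuit classes are non-uniform. The class $\NC$ consists of the functions
of $N$ bits computed in depth $O(\log N)$ by arbitrary gates with two inputs.
The class $\TC\subseteq\NC$ consists of those computed in constant depth and
polynomial size by majority gates and negations. Labels are written in binary,
so a test on $\Omega_n$ has $\Theta(d^n)$ input bits.

\begin{defn*}[Hardness]
A map $\{0,1\}^N\to\Omega_n$ is \emph{$m$-local} if each output label depends on
at most $m$ input bits. A sequence of tests $(F_n)$ is \emph{$\NC$-hard} if
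there is a constant $m$ such that every $f$ in $\NC$ can be written, for all
large input lengths $N$, as
\[
f(x)=\mathbf 1\Big\{\sum_{i=1}^J F_n(\Psi_i(x))\ge\tau\Big\}
\]
with $n=O(\log N)$, $J=N^{O(1)}$, a threshold $\tau$, and $m$-local maps
$\Psi_i$.
\end{defn*}

In particular, an $\NC$-hard sequence is not in $\TC$ unless $\TC=\NC$. Our main
result is the following.

\begin{thm}\label{thm:main}
Suppose that $d\lambda^2<1$. There is $c>0$ such that every sequence of tests
with $\adv(F_n)\ge e^{-cn}$ for all large $n$ is $\NC$-hard. If the model is
reconstructible, then $\NC$ contains a sequence of tests with advantage bounded
away from zero.
\end{thm}

The substance of the theorem is its first half. We obtain it by disguising an
arbitrary computation as a typical sample of the model.

\begin{thm}\label{thm:encode}
Suppose that $d\lambda^2<1$. There are constants $m,C_0,c_0>0$ with the
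following property. Let $f:\{0,1\}^N\to\{0,1\}$ have a circuit of depth
$s\ge1$ with two-input gates, let $a_0,a_1\in[q]$, and let $n\ge C_0s$. Then
there is a random $m$-local map $\Psi:\{0,1\}^N\to\Omega_n$ such that, for every
$x$, the law of $\Psi(x)$ depends only on $f(x)$ and is within total variation
distance $e^{-c_0n}$ of $P^n_{a_{f(x)}}$.
\end{thm}

Taking $f$ to be parity gives a lower bound that needs no complexity assumption.

\begin{cor}\label{cor:ptf}
Suppose that $d\lambda^2<1$. There are $C,c>0$ such that every real polynomial
$p$ of degree $k\ge1$ in the indicators $\Ind{\sigma_v=a}$, $v\in L_n$,
satisfies $\adv(\Ind{p>0})\le Cke^{-cn}$.
\end{cor}

When $d\lambda^2>1$, some function of the label counts has advantage bounded
away from zero~\cite{KS,MP}, and every such function is in $\TC$. So if
$\TC\ne\NC$, the Kesten--Stigum bound is the threshold for reconstruction in
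$\TC$ for every chain. We do not treat the critical case $d\lambda^2=1$, and we
make no attempt to optimise the constants.

\subsection{Motivation from Computational Complexity}

The Kesten--Stigum bound is predicted to be the limit of efficient inference in
sparse block models~\cite{DKMZ}. On the tree itself belief propagation is
efficient and optimal, so any change in difficulty at the bound must concern a
finer resource than running time.

Several results exhibit such a change for particular kinds of estimators. Below
the bound the label counts are useless~\cite{MP}, and so are all estimators once
enough noise is added to the leaves~\cite{JM}. Koehler and Mossel~\cite{KM}
showed that polynomials of degree $|L_n|^c$ are uncorrelated with the root when
$\lambda=0$. Huang and Mossel~\cite{HM1,HM2} showed that the correlation tends
to zero for general chains below the bound, first for logarithmic degree and
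then for degree $|L_n|^c$. Those theorems concern the value of a polynomial,
whereas Corollary~\ref{cor:ptf} concerns its sign.

The closest earlier work is~\cite{MMS}. Its hard chain is derived from the word
problem of the group $A_5$, which is $\NC$-complete~\cite{Bar} and randomly
self-reducible. To our knowledge, hardness was not known for any of the standard
models listed above. There are two obstacles. A general chain has no group
structure to exploit. Also, when $\lambda\ne0$ the error in
Theorem~\ref{thm:encode} cannot be zero: the law of a single leaf would then
determine $f(x)$ for suitable $a_0,a_1$, and $f$ would be a polynomial of degree
at most $m$. A reduction must therefore make errors, and it must stop them from
accumulating over the exponentially many vertices of the tree.

In the language of cryptography, Theorem~\ref{thm:encode} gives a local
randomised encoding~\cite{AIK} whose output law is prescribed in advance.

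\subsection{Outline of the proof}

Sly and Zhang~\cite{SZ} control a recursion on high-dimensional distributions in
two steps. They find a law in a simple family which one round of the recursion
strictly improves. They then let a player, Alice, randomise the configuration so
that the observer is returned to exactly that law, and the same estimate applies
in the next round. The strict improvement leaves room for a small perturbation
in every round, which they use to pass from Poisson to regular trees.

Our error control parallels these steps with the direction of comparison reversed. Our Alice must
produce the leaves without knowing the label of the root. We keep track of the
probability that she would need to be told that label in order to be exact, so
our simple family consists of the erasure channels. Below the Kesten--Stigum
bound the recursion strictly lowers this probability once it is small. In every
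round Alice restores it to one fixed value $\eta_0$, and she spends the
difference on one step of the computation. This is done in
Section~\ref{sec:alg}. The alternation of computing and restoring also recalls
von Neumann's reliable circuits~\cite{vN}. In Section~\ref{sec:gate} we
construct the steps of the computation from two elementary couplings.

\section{Encoding algorithm}\label{sec:alg}

We assume $d\lambda^2<1$ throughout Sections~\ref{sec:alg} and~\ref{sec:gate}.
A \emph{channel} is a family $W=(W_a)_{a\in[q]}$ of probability measures on a
finite set. If the set is $\Omega_n$, the channel has \emph{depth} $n$. For a
channel $R$ of depth $n$ and any channel $W$, put
\[
(R*W)_a=\sum_{\sigma\in\Omega_n}R_a(\sigma)\bigotimes_{u\in L_n}W_{\sigma_u}.
\]
This operation is associative, and $P^n*P^{n'}=P^{n+n'}$. A channel $R$ of depth
$n$ is \emph{$\eta$-admissible} if
\[
(1-\eta)R_a(\sigma)\le P^n_a(\sigma)\qquad\text{for all }a\in[q],\ \sigma\in\Omega_n.
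\]
In that case $R_a$ and $P_a^n$ are within total variation distance $\eta$.

A \emph{class} on a finite set $X$ is a nonempty set of maps $X\to[q]$ which is
closed under composition on the left with all maps $[q]\to[q]$. Every class
contains the constant maps, and a union of classes is a class.

\begin{defn}[Encoding]
A channel $R$ of depth $n$ \emph{encodes} $\phi:X\to[q]$ \emph{over} a class
$\cF$ if there is a random array $(\psi_u)_{u\in L_n}$ of members of $\cF$ such
that
\[
(\psi_u(x))_{u\in L_n}\sim R_{\phi(x)}\qquad\text{for every }x\in X.
\]
For classes $\cG,\cF$ we write $\cG\enc n\eta\cF$ if a single $\eta$-admissible
channel of depth $n$ encodes every member of $\cG$ over $\cF$.
\end{defn}

Thus the output law may differ from that of the model, but it must depend on
$\phi$ and $x$ only through $\phi(x)$.

\begin{prop}\label{prop:basic}
Let $\cF,\cG,\cH$ be classes on $X$.
\begin{enumerate}
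\item Every channel of depth $n$ encodes every member of $\cF$ over $\cF$. In
particular $\cF\enc n0\cF$.
\item If $\cH\enc n\eta\cG$ and $\cG\enc{n'}{\eta'}\cF$, then
$\cH\enc{n+n'}{\eta+d^n\eta'}\cF$.
\item Let $H$ be a nonempty set of maps $X'\to X$, and write
$\cF\circ H=\{\phi\circ h:\phi\in\cF,\,h\in H\}$. If $\cG\enc n\eta\cF$, then
$\cG\circ H\enc n\eta\cF\circ H$.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), draw $\sigma^a\sim R_a$ for each $a$ and set
$\psi_u(x)=\sigma_u^{\phi(x)}$. For (2), let $R,R'$ be the two channels. Encode
$\phi$ by $R$ and then, given the resulting array, encode its entries
independently by $R'$. This encodes $\phi$ by $R*R'$. We may assume
$\eta,\eta'\le1$, and then
$(1-\eta)(1-\eta')^{d^n}(R*R')_a\le P_a^{n+n'}$, which gives admissibility. For
(3), use the array $(\psi_u\circ h)$.
\end{proof}

\subsection{Erasure channels and the tree recursion}

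Let $\theta_n=\max_a\sum_b|M^n(a,b)-\pi_b|$. Since $\theta_n^{1/n}\to\lambda$,
\begin{equation}\label{eq:theta}
d^n\theta_n^2\to0.
\end{equation}
Fix $r\ge1$ such that $d^r\theta_r^2\le1/16$ and all entries of $M^r$ are
positive.

Let $\Er^\eta$ be the channel that reveals its input with probability $\eta$ and
otherwise outputs the symbol~``?''. The next lemma says that many levels of the
recursion turn $\Er^{\eta_0}$ into a channel which can be simulated from
$\Er^\eta$ with $\eta$ much smaller than $\eta_0$. It is a form of the robust
non-reconstruction theorem of Janson and Mossel~\cite{JM}. We include a proof
because we allow $M$ to have zero entries.

\begin{lem}\label{lem:erasure}
There is $\eta_0\in(0,1)$ such that for every $i\ge0$ the channel
$W=P^{ir}*\Er^{\eta_0}$ satisfies
\[
\sum_y\min_aW_a(y)\ge1-q2^{-i}.
\]
\end{lem}

\begin{proof}
For any channel $W$ put $\overline W=\sum_a\pi_aW_a$ and
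$\xi_a=W_a/\overline W-1$, and let
$\chi(W)=\max_a\E_{\overline W}\xi_a^2$. Note that $\E_{\overline W}\xi_a=0$ and
$\sum_a\pi_a\xi_a=0$.

Suppose that $\chi=\chi(W)\le1$. Let $(Y_u)_{u\in L_r}$ be independent with law
$\overline W$. The density of $(P^r*W)_a$ with respect to their joint law is
\[
Z_a=\sum_{S\subseteq L_r}Z_{a,S},\qquad
Z_{a,S}=\sum_\sigma P^r_a(\sigma)\prod_{u\in S}\xi_{\sigma_u}(Y_u).
\]
Terms with different sets $S$ are orthogonal, $Z_{a,\varnothing}=1$, and
$\E Z_{a,S}^2\le\chi^{|S|}$ by Jensen's inequality. For singletons,
\[
Z_{a,\{u\}}=\sum_b\big(M^r(a,b)-\pi_b\big)\xi_b(Y_u),
\qquad\text{so}\qquad \E Z_{a,\{u\}}^2\le\theta_r^2\chi.
\]
The singleton terms cancel in $Z=\sum_a\pi_aZ_a$. Hence, for a constant $C$,
\[
\E(Z-1)^2\le C\chi^2,\qquad \E(Z_a-Z)^2\le d^r\theta_r^2\chi+C\chi^2 .
\]
Let $\pi_*=\min_a\pi_a$. Since $0\le Z_a\le Z/\pi_*$, we have
$(Z_a-Z)^2/Z\le Z/\pi_*^2$. Splitting according to whether $Z\ge1/2$ and using
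Chebyshev's inequality,
\[
\chi(P^r*W)=\max_a\E\Big[\frac{(Z_a-Z)^2}{Z};\,Z>0\Big]
\le2\max_a\E(Z_a-Z)^2+\frac{\Pr(Z<1/2)}{\pi_*^2}
\le\frac\chi8+C'\chi^2 .
\]
So there is $\chi_0\in(0,1)$ such that $\chi(P^r*W)\le\chi(W)/4$ whenever
$\chi(W)\le\chi_0$.

Take $\eta_0=\pi_*\chi_0$. Then $\chi(\Er^{\eta_0})\le\eta_0/\pi_*=\chi_0$, and
so $W=P^{ir}*\Er^{\eta_0}$ has $\chi(W)\le4^{-i}$. Finally,
\[
1-\sum_y\min_aW_a(y)=\E_{\overline W}\max_a(-\xi_a)
\le\sum_a\E_{\overline W}|\xi_a|\le q\sqrt{\chi(W)}.\qedhere
\]
\end{proof}

Our second ingredient says that arbitrary maps can be reduced to maps of
boundedly many bits by finitely many steps, each with small error. Its proof
occupies Section~\ref{sec:gate}.

\begin{thm}\label{thm:gate}
For every $\eta\in(0,1)$ there are integers $\ell,m\ge1$ with the following
property. For every $j\ge1$ there are classes
$\cC_0\subseteq\dots\subseteq\cC_t$ on $\{0,1\}^j$ such that $\cC_0$ consists of
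the maps depending on at most $m$ coordinates, $\cC_t$ consists of all maps, and
$\cC_{i+1}\enc\ell\eta\cC_i$ for $0\le i<t$.
\end{thm}

This does not yet give Theorem~\ref{thm:encode}. In
Proposition~\ref{prop:basic}(2) each step multiplies the earlier error by
$d^\ell$, and $\ell$ itself depends on $\eta$. We deal with this next.

\subsection{Restoring the fixed point}

\begin{lem}\label{lem:restore}
If $\cG\enc n{\eta_0}\cF$, then $\cG\enc{n+ir}{q2^{-i}}\cF$ for every $i\ge0$.
\end{lem}

\begin{proof}
Let $R$ be the given channel. By admissibility there is a channel $S$ of depth
$n$ with
\begin{equation}\label{eq:split}
P_b^n=(1-\eta_0)R_b+\eta_0S_b\qquad(b\in[q]).
\end{equation}
We use exactly the weight $\eta_0$ here, even if $R$ is admissible with a
smaller one. Alice can produce $R_b$ without knowing $b$, but she must know $b$
to produce $S_b$.

Let $W=P^{ir}*\Er^{\eta_0}$. For $y\in([q]\cup\{?\})^{L_{ir}}$ with $W_a(y)>0$,
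define a law $Q_{a,y}$ on $\Omega_{ir+n}$ as follows. Draw $\sigma$ from
$P_a^{ir}$ conditioned on $\sigma_u=y_u$ wherever $y_u\ne{?}$. Then,
independently below each $u\in L_{ir}$, place a sample of $S_{\sigma_u}$ if
$y_u\ne{?}$ and a sample of $R_{\sigma_u}$ if $y_u={?}$. By~\eqref{eq:split},
\[
P_a^{ir+n}=\sum_yW_a(y)\,Q_{a,y}.
\]
Let $\mu$ be the probability measure proportional to $\min_aW_a$. It is well
defined because the word with no revealed label has positive probability under
every $W_a$. By Lemma~\ref{lem:erasure}, the channel
\[
R'_a=\sum_y\mu(y)\,Q_{a,y}
\]
is $q2^{-i}$-admissible. Given $\phi\in\cG$, Alice acts as follows.
\begin{enumerate}
\item She draws $y\sim\mu$. For each $a\in[q]$ she draws $\sigma^a$ from
$P_a^{ir}$ conditioned to agree with the revealed labels of $y$.
\item Below each $u$ with $y_u\ne{?}$ she writes an independent sample of
$S_{y_u}$, regarded as an array of constant maps.
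\item For each $u$ with $y_u={?}$, the map $x\mapsto\sigma_u^{\phi(x)}$ belongs
to $\cG$. Below $u$ she writes an independent encoding of this map by $R$ over
$\cF$.
\end{enumerate}
All entries of the resulting array lie in $\cF$. Given $y$, its value at $x$ has
law $Q_{\phi(x),y}$. Therefore $R'$ encodes $\phi$ over $\cF$.
\end{proof}

\begin{cor}\label{cor:fixed}
For every $\ell$ there is $\ell'$ such that, for all classes on any finite set,
\[
\cH\enc\ell{\eta_0/2}\cG\quad\text{and}\quad\cG\enc n{\eta_0}\cF
\qquad\text{imply}\qquad\cH\enc{n+\ell'}{\eta_0}\cF .
\]
\end{cor}

\begin{proof}
Choose $i$ with $d^\ell q2^{-i}\le\eta_0/2$ and put $\ell'=\ell+ir$. Apply
Lemma~\ref{lem:restore} and then Proposition~\ref{prop:basic}(2).
\end{proof}

\subsection{Circuits}

\begin{proof}[Proof of Theorem~\ref{thm:encode}]
Take $\ell,m$ from Theorem~\ref{thm:gate} with $\eta=\eta_0/2$, and let
$\cC_0,\dots,\cC_t$ be its classes for $j=2m$. Take $\ell'$ from
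Corollary~\ref{cor:fixed}. All these objects depend only on $d$ and $M$.

Let $\cF_s$ be the class on $\{0,1\}^N$ of maps $h(g_1,\dots,g_m)$, where
$h:\{0,1\}^m\to[q]$ is arbitrary and the $g_i$ have circuits of depth at most
$s$. Circuits of depth $0$ are input bits, so the members of $\cF_0$ depend on
at most $m$ bits. Let $H_s$ be the set of maps $(g_1,\dots,g_{2m})$ whose
components have depth at most $s$. Removing the top gate of each $g_i$ shows
that
\[
\cF_{s+1}\subseteq\cC_t\circ H_s,\qquad\text{while}\qquad\cC_0\circ H_s=\cF_s .
\]
By Proposition~\ref{prop:basic}(3),
$\cC_{i+1}\circ H_s\enc\ell{\eta_0/2}\cC_i\circ H_s$. Starting from
$\cF_0\enc00\cF_0$ and applying Corollary~\ref{cor:fixed} $st$ times, we get
\[
\cF_s\enc{st\ell'}{\eta_0}\cF_0 .
\]

For $n\ge2st\ell'$ write $n=st\ell'+ir+k$ with $0\le k<r$, so that
$i\ge n/(2r)-1$. Lemma~\ref{lem:restore} adds $ir$ levels, and
Proposition~\ref{prop:basic}(1) and~(2) add the remaining $k$. This gives
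$\cF_s\enc n\eta\cF_0$ with $\eta=2qd^r2^{-n/(2r)}$. For suitable $C_0,c_0$ we
have $\eta\le e^{-c_0n}$ whenever $n\ge C_0s$. The map $x\mapsto a_{f(x)}$ lies
in $\cF_s$, and its encoding is the required $\Psi$.
\end{proof}

For the second half of Theorem~\ref{thm:main} we use the following fact, which
is proved in Section~\ref{sec:app}. An $\NC$ algorithm for the symmetric binary
channel was given in~\cite{MMS}.

\begin{fact}\label{fact:bp}
For any $d$ and $M$ there are circuits of depth $O(n)$ with two-input gates
which, on every configuration in $\Omega_n$ of positive probability, compute the
posterior law of $\sigma_\rho$ to within $2^{-n}$.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $c=c_0/2$. Let $f$ be in $\NC$. For input length $N$ choose a bound
$s=\Theta(\log N)$ on its depth, and let $n=\lceil C_0s\rceil$. Choose $a_0,a_1$
with $P^n_{a_1}(F_n=1)-P^n_{a_0}(F_n=1)=\adv(F_n)$, and take $\Psi$ from
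Theorem~\ref{thm:encode}. Then $\Pr(F_n(\Psi(x))=1)=p_{f(x)}$, where for large
$N$
\[
p_1-p_0\ge e^{-cn}-2e^{-c_0n}\ge\tfrac12e^{-cn}.
\]
Take $J=\lceil16Ne^{2cn}\rceil=N^{O(1)}$ independent copies $\Psi_i$, and let
$\tau=J(p_0+p_1)/2$. By Hoeffding's inequality, for each $x$ the comparison of
$\sum_iF_n(\Psi_i(x))$ with $\tau$ gives the wrong value with probability at
most $e^{-2N}<2^{-N}$. As in Adleman's argument~\cite{Adl}, some choice of
$\Psi_1,\dots,\Psi_J$ is then correct for all $x$.

If the model is reconstructible, choose $a,b$ maximising the total variation
distance between $P^n_a$ and $P^n_b$. The likelihood ratio test for this pair,
computed from the approximate posterior of Fact~\ref{fact:bp}, lies in $\NC$.
Its advantage is at least that distance minus $O(2^{-n})$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ptf}]
We use the following result of Aspnes, Beigel, Furst and Rudich~\cite{ABFR}: the
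sign of a real polynomial of degree $k'\ge1$ on $\{0,1\}^N$ agrees with parity
on at most a fraction $\frac12+O(k'/\sqrt N)$ of the inputs.

We may assume $n\ge C_0$. Let $s=\lfloor n/C_0\rfloor$ and let $f$ be the parity
of $N=2^s$ bits. Let $F=\Ind{p>0}$, and take $a_0,a_1,\Psi$ as in the last
proof. For uniform $x$,
\[
\Pr\big(F(\Psi(x))=f(x)\big)\ge\tfrac12+\tfrac12\adv(F)-e^{-c_0n}.
\]
For every value of $\Psi$ the polynomial $p\circ\Psi$ has degree at most $mk$,
and subtracting a small constant removes its zeros without changing
$F\circ\Psi$. Hence $\adv(F)\le2e^{-c_0n}+O(mk2^{-s/2})$.
\end{proof}

\section{Proof of Theorem~\ref{thm:gate}}\label{sec:gate}

Fix $\eta\in(0,1)$. In Section~\ref{sec:lists} we find admissible channels for
which no single leaf says anything about the root. In Section~\ref{sec:patterns}
we use them to turn the theorem into a problem about partitions of the cube,
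which is solved in the last two subsections.

\subsection{Distribution of a single leaf}\label{sec:lists}

Call a channel $R$ of depth $\ell$ \emph{balanced} if, for each $u\in L_\ell$,
the law of $\sigma_u$ under $R_a$ does not depend on $a$. We will use twice that
\begin{equation}\label{eq:mono}
P_a^\ell(b,b,\dots,b)>0\qquad\text{for all }a,b\in[q]\text{ and }\ell\ge r.
\end{equation}
Indeed, the chain has a path of length $\ell$ from $a$ to $b$, and all vertices
of level $i$ can take its $i$-th label.

\begin{lem}\label{lem:balanced}
For all large $\ell$ there is a balanced channel $R$ of depth $\ell$ with
$R_a\le(1+\eta)P_a^\ell$ for every $a$.
\end{lem}

\begin{proof}
Let $U$ be the uniform law on the $q$ constant configurations in $\Omega_r$.
By~\eqref{eq:mono} we can write $P_b^r=\kappa U+(1-\kappa)P'_b$ for some
$\kappa\in(0,1)$ and some channel $P'$. So $P_a^\ell$ can be sampled as follows.
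Broadcast to level $\ell-r$, and declare each vertex there \emph{free}
independently with probability $\kappa$. All descendants in $L_\ell$ of a free
vertex receive one common uniform label. Below any other vertex $v$ use
$P'_{\sigma_v}$.

Let $J_b$ be the number of free vertices whose descendants receive $b$. Let
$b^*$ maximise $J_b$, with ties broken uniformly. By the symmetry between
labels, $b^*$ is uniform, and it is independent of the set of free vertices
together with the labels below the other vertices. Put
\[
\gamma=\E[J_1\mid b^*=1]-\E[J_1\mid b^*=2].
\]
The first term is $\E\max_bJ_b$ and the second is at most $\E J_1$. Thus
$\gamma\ge\frac12\E|J_1-J_2|\ge c\,d^{\ell/2}$ for large $\ell$, by the central
limit theorem.

For a small vector $z\in\mathbb R^q$ with sum zero, reweight the experiment by
the density $1+qz_{b^*}$. This does not change the probability that a given leaf
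lies below a non-free vertex and has label $b$. It adds $\gamma z_b$ to
$\E J_b$. The vertices of level $\ell-r$ contribute equally to $\E J_b$, so the
law of each leaf changes by $\gamma z/d^{\ell-r}$. Let $R_a$ be the law of the
leaves obtained with
\[
z=d^{\ell-r}\gamma^{-1}\big(\pi-M^\ell(a,\cdot)\big).
\]
Every leaf then has law $\pi$. By~\eqref{eq:theta},
$\|z\|_\infty=O(d^{\ell/2}\theta_\ell)\to0$, so the density lies in
$[1-\eta,1+\eta]$ for large $\ell$.
\end{proof}

Fix such an $\ell\ge r$, put $w=d^\ell$, and identify $L_\ell$ with $[w]$.

\begin{lem}\label{lem:lists}
There is $K\ge1$ such that for each $k\in\{K,K+1\}$ the following holds. There
are lists $\cM_1,\dots,\cM_q$, each of $k$ configurations in $\Omega_\ell$ with
repetitions allowed, whose uniform distributions form a balanced
$\eta$-admissible channel.
\end{lem}

\begin{proof}
The balanced channels in which each $R_a$ vanishes outside the support of
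$P_a^\ell$ form a polytope defined over $\mathbb Q$, so its rational points are
dense in it. The channel of Lemma~\ref{lem:balanced} belongs to this polytope
and satisfies
\begin{equation}\label{eq:strict}
(1-\eta)R_a(\sigma)<P_a^\ell(\sigma)\qquad\text{whenever }P_a^\ell(\sigma)>0.
\end{equation}
Hence some rational point $R$ also satisfies~\eqref{eq:strict}. Let $K$ be a
common denominator, and put $KR_a(\sigma)$ copies of each $\sigma$ in $\cM_a$.

For $k=K+1$, append the configuration $(1,\dots,1)$ to every list. The channel
remains balanced. By~\eqref{eq:mono} and~\eqref{eq:strict}, it remains
$\eta$-admissible if $K$ was chosen large enough.
\end{proof}

The two coprime lengths rule out modular obstructions. To see why this matters,
imagine that siblings were not independent but were random bits whose sum modulo
$2$ is the label of their parent. No single leaf would be informative, and yet
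the root would just be the parity of the leaves.

\subsection{Reformulating the problem}\label{sec:patterns}

Put $h=wK+1$, choose $D_0$ with $2^{D_0-1}\ge h$, and set
\begin{equation}\label{eq:param}
D=D_0+wh^2,\qquad m=w(w+D).
\end{equation}
Fix $j$, and let $\cC_0$ be as in Theorem~\ref{thm:gate}. There are finitely
many maps on $\{0,1\}^j$, so there is a strictly increasing chain of classes
$\cC_0\subset\dots\subset\cC_t$ with $\cC_{i+1}\enc\ell\eta\cC_i$ which cannot
be extended. We must show that $\cC_t$ contains every map.

A \emph{pattern} $\Pi$ is a collection of disjoint nonempty subsets of
$\{0,1\}^j$, called \emph{blocks}. The uncovered set, which may be empty, is the
\emph{background}. Let $[\Pi]$ be the class of maps that are constant on each
block and constant on the background. Call $\Pi$ \emph{good} if
$[\Pi]\subseteq\cC_t$. We \emph{refine} a pattern by splitting blocks or by
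making new blocks out of the background. Refining enlarges $[\Pi]$, so a pattern
with a good refinement is good.

Suppose that one $\eta$-admissible channel of depth $\ell$ encodes all of
$[\Pi]$ over $\cC_t$. Then $\cC_t\cup[\Pi]\enc\ell\eta\cC_t$ by
Proposition~\ref{prop:basic}(1). Since the chain cannot be extended, $\Pi$ is
good. The next two lemmas apply this observation.

\begin{lem}\label{lem:star}
Let $B_1,\dots,B_w$ be distinct blocks of $\Pi$, and let $A$ be another block or
the background. Suppose that for each $u\in[w]$ the pattern $\Pi_u$ obtained by
merging $B_u$ into $A$ is good. Then $\Pi$ is good.
\end{lem}

\begin{proof}
Fix a balanced $\eta$-admissible channel $R$ of depth $\ell$, and let
$\phi\in[\Pi]$. Treat the background as one more block, with an arbitrary value
of $\phi$ if it is empty. Draw $\sigma^A\sim R_{\phi(A)}$. For each $u$, draw
$\sigma^{B_u}$ from $R_{\phi(B_u)}$ conditioned on $\sigma_u^{B_u}=\sigma_u^A$.
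Because $R$ is balanced, this is well defined and $\sigma^{B_u}$ has
unconditional law $R_{\phi(B_u)}$. For every other block $B$ draw
$\sigma^B\sim R_{\phi(B)}$.

Set $\psi_u(x)=\sigma_u^B$, where $B$ is the block containing $x$. The array has
law $R_{\phi(x)}$ at each $x$, and $\psi_u\in[\Pi_u]\subseteq\cC_t$.
\end{proof}

Letting each leaf drop a different distinction is in the spirit of
near-unanimity interpolation~\cite{BP} and of player simulation in secure
computation~\cite{HiM}.

\begin{lem}\label{lem:match}
Let $k\in\{K,K+1\}$. Let a block $A$ of $\Pi$ be the disjoint union of nonempty
sets $A_1,\dots,A_k$, and let $B_1,\dots,B_k$ be disjoint nonempty subsets of
the background. Suppose that for every permutation $\tau$ of $[k]$ the pattern
$\Pi_\tau$, obtained by replacing $A$ with the $k$ blocks $A_i\cup B_{\tau(i)}$,
is good. Then $\Pi$ is good.
\end{lem}

\begin{proof}
Let $R$ be the channel given by the lists of length $k$ in
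Lemma~\ref{lem:lists}. Let $\phi\in[\Pi]$ take the value $a$ on $A$ and $b$ on
the background. Assign the entries of $\cM_a$ to $A_1,\dots,A_k$ in uniformly
random order, and likewise the entries of $\cM_b$ to $B_1,\dots,B_k$. Assign one
sample of $R_{\phi(B)}$ to each other block $B$, and one sample of $R_b$ to the
rest of the background.

Let $\psi_u(x)$ be the $u$-th label of the configuration assigned to $x$. The
array has law $R_{\phi(x)}$ at each $x$. Since $R$ is balanced, each label
occurs in position $u$ equally often in $\cM_a$ and in $\cM_b$. So there is a
permutation $\tau$, depending on $u$ and on the random orders, such that
$\psi_u$ takes the same value on $A_i$ and $B_{\tau(i)}$ for every $i$. Hence
$\psi_u\in[\Pi_\tau]\subseteq\cC_t$.
\end{proof}

\subsection{Enlarging a subcube}

A \emph{subcube} $B$ is a subset of $\{0,1\}^j$ obtained by fixing the values of
some coordinates, and $\codim B$ is the number of these coordinates.

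Let $Z$ be a subcube, and let $B\subseteq Z$ be obtained by fixing $D$ further
coordinates. The $2^D$ settings of these coordinates divide $Z$ into
\emph{cells}. We identify the cells with the points of $\{0,1\}^D$, translated
so that $B$ is the origin, and we identify a set of cells with its union. A
\emph{domino} is the union of two adjacent cells. It is a subcube of codimension
$\codim B-1$.

\begin{lem}\label{lem:domino}
Let $Z$ lie in the background of a pattern $\Pi$. If $\Pi\cup\Delta$ is good for
every collection $\Delta$ of disjoint dominoes, then $\Pi\cup\{B\}$ is good.
\end{lem}

\begin{proof}
In $\{0,1\}^{D_0}\times\{0\}^{D-D_0}$ choose a set $V_0$ of $h$ cells of even
weight, including $B$, and a set $V_1$ of $h$ cells of odd weight. A \emph{pair}
will mean a set $\{y,z\}$ with $y\in V_0$ and $z\in V_1$.

By~\eqref{eq:param} we can give each triple
$(y,z,u)\in V_0\times V_1\times[w]$ its own coordinate among the last $D-D_0$.
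Take a shortest path from $y$ to $z$, endpoints included, and flip this
coordinate in all its cells. Call the resulting set $I(y,z,u)$. These sets are
disjoint from each other and from $V_0\cup V_1$. Both $I(y,z,u)$ and
$I(y,z,u)\cup\{y,z\}$ are paths with an even number of cells, so both are
disjoint unions of dominoes.

\textbf{Part 1:} Let $\cP$ be a collection of disjoint pairs. Let $\Delta$ be a
collection of disjoint dominoes avoiding $\{y,z\}$ and $I(y,z,u)$ for all
$\{y,z\}\in\cP$ and all $u$. We show by induction on $|\cP|$ that
$\Pi\cup\cP\cup\Delta$ is good.

For empty $\cP$ this is the hypothesis. Otherwise take $\{y,z\}\in\cP$, and
refine the pattern by adding the $w$ blocks $I(y,z,u)$. Merge any one of these
into $\{y,z\}$. The merged block and the other $w-1$ new blocks can be split
into dominoes, which avoid the remaining pairs and their sets $I$. The result is
good by induction, so the merged pattern is good. Lemma~\ref{lem:star} completes
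the step.

\textbf{Part 2:} Let $\cP$ be a collection of pairs and $\cA$ a collection of
subsets of $V_0$ of size $K$ or $K+1$, with all these sets disjoint. We show by
induction on $|\cA|$ that $\Pi\cup\cP\cup\cA$ is good.

For empty $\cA$ this is Part~1. Otherwise take $A\in\cA$. Since
$|\cP|+|A|\le h$, we can choose $|A|$ cells of $V_1$ in the background. Any
matching of these with the cells of $A$ replaces $A$ by pairs, and so gives a
good pattern by induction. Lemma~\ref{lem:match} completes the step.

\textbf{Part 3:} Divide $V_0\setminus\{B\}$ into sets $A_1,\dots,A_w$ of $K$
cells each, and refine $\Pi\cup\{B\}$ by adding them as blocks. Merging any
$A_u$ into $B$ leaves, besides $\Pi$, one block of $K+1$ cells and $w-1$ blocks
of $K$ cells. This pattern is good by Part~2. By Lemma~\ref{lem:star},
$\Pi\cup\{B\}$ is good.
\end{proof}

\subsection{Final step}

\begin{proof}[Proof of Theorem~\ref{thm:gate}]
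We show that every pattern whose blocks are subcubes is good, by induction on
the integer
\[
\Phi(\Pi)=\sum_{B\in\Pi}2^{D\codim B}.
\]
There are three cases.
\begin{enumerate}
\item $\Pi$ has at least $w$ blocks. Merging a block into the background deletes
it and lowers $\Phi$. So $\Pi$ is good by induction and Lemma~\ref{lem:star}.

\item $\Pi$ has fewer than $w$ blocks, all of codimension at most $w+D$. Then
every map in $[\Pi]$ depends on at most $m$ coordinates, so
$[\Pi]\subseteq\cC_0$.

\item $\Pi$ has fewer than $w$ blocks, and some block $B$ has $\codim B>w+D$.
Every other block is disjoint from $B$, so there is a coordinate which it and
$B$ fix to different values. Mark one such coordinate for each other block. At
least $D$ of the coordinates fixed by $B$ are unmarked. Releasing $D$ of them
gives a subcube $Z\supseteq B$ in the background of $\Pi\setminus\{B\}$.

A collection $\Delta$ of disjoint dominoes in $Z$ has at most $2^{D-1}$ members,
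so
\[
\Phi(\Delta)\le2^{D-1}\,2^{D(\codim B-1)}<2^{D\codim B}.
\]
Hence $(\Pi\setminus\{B\})\cup\Delta$ is good by induction, and $\Pi$ is good by
Lemma~\ref{lem:domino}.
\end{enumerate}
In particular the pattern of all singletons is good, so $\cC_t$ contains every
map. The integers $\ell$ and $m$ were chosen before $j$, as required.
\end{proof}

\section{Appendix}\label{sec:app}

\begin{proof}[Proof of Fact~\ref{fact:bp}]
We run belief propagation on logarithms and produce the most significant digits
first, as in on-line arithmetic~\cite{TE}. Let $\Lambda=Cd^n$ for a large
constant $C$. For $v\in L_n$ put $z_v(a)=-\Lambda\Ind{a\ne\sigma_v}$. For a
vertex $v$ with children $u_1,\dots,u_d$ put
$z_v=G(z_{u_1},\dots,z_{u_d})$, where
\[
G(z_1,\dots,z_d)(a)=\sum_{i=1}^d\log\sum_bM(a,b)e^{z_i(b)}.
\]
Then
\[
e^{z_\rho(a)}=\sum_{\tau\in\Omega_n}P_a^n(\tau)\,e^{-\Lambda|\{v:\tau_v\ne\sigma_v\}|}
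\in\big[P^n_a(\sigma),\,P^n_a(\sigma)+e^{-\Lambda}\big].
\]
A configuration of positive probability has probability at least $e^{-O(d^n)}$.
So for large $C$ it is enough to find $z_\rho$ to within $2^{-n-4}$.

The map $G$ is $d$-Lipschitz in the supremum norm, and
$\|z_v\|_\infty\le\Lambda d^n\le2^I$ for an integer $I=O(n)$. Fix $k$ with
$2^k\ge2d$. Put $z_v^0=0$. For $i\ge1$, obtain $z_v^i$ by rounding to the
nearest multiples of $2^{I-i}$ the entries of $z_v$ if $v$ is a leaf, and those
of $G(z_{u_1}^{i+k},\dots,z_{u_d}^{i+k})$ otherwise. By induction from the
leaves, $\|z_v^i-z_v\|_\infty\le2^{I-i}$. The \emph{$i$-th digit}
$2^{i-I}(z_v^i-z_v^{i-1})$ therefore lies in $\{-3,\dots,3\}^q$. At a leaf it is
a function of the label. At any other vertex it is a function of the first $i+k$
digits of the children.

Suppose that bits $\beta_1,\dots,\beta_J$ are given and $\beta_p$ is available
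at depth $T+2p$. Then any Boolean function of them is available at depth
$T+2J+2$, by induction and the expansion
$g=(\beta_J\wedge g_1)\vee(\neg\beta_J\wedge g_0)$.

Let $\kappa$ be the number of bits needed for one digit of each of $d$ vertices.
Suppose that, for all $i$, the $i$-th digits of the children of $v$ are
available at depth $T+2\kappa i$. List their bits in order of $i$. The $p$-th
bit is available at depth $T+2\kappa+2p$, so the $i$-th digit of $v$ is
available at depth
\[
\big(T+2\kappa(k+1)+2\big)+2\kappa i .
\]
Thus $T$ grows by a constant at each level, and the first $I+n+4$ digits of the
root are available at depth $O(n)$. Each output bit is a function of these
$O(n)$ bits, so it too is available at depth $O(n)$.
\end{proof}

\end{document}
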